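\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Random point interactions in two dimensions]{Two dimensional Schr\"odinger operators with random point interactions: the Boltzmann--Grad limit and quantum diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Laplacian in the plane with point interactions of an arbitrary fixed strength, placed at the points of a Poisson process of small density $\rho$. We prove that the phase space distribution of a wave packet follows the linear Boltzmann equation, with the collision rate given by the exact cross section of one centre. The approximation holds in mean square with respect to the configuration, at each fixed time up to $\rho^{-1-\kappa}$, and the error is a power of $\rho$.

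Since this is longer than the mean free time $\rho^{-1}$, we obtain both the Boltzmann--Grad limit and diffusive spreading of the wave function, with an explicit diffusion constant.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $Y\subset\R^2$ be locally finite and let $\alpha\in\R$. The operator $H_{\alpha,Y}$ acts as $-\Delta$ on $\R^2\setminus Y$. Its domain consists of those $u\in L^2(\R^2)\cap H^2_{\rm loc}(\R^2\setminus Y)$ for which this Laplacian is square integrable and
\[
u(x)=q_y\Big(\alpha-\frac1{2\pi}\log|x-y|\Big)+o(1),\qquad x\to y\in Y,
\]
for some numbers $q_y$. Put $H_0=-\Delta$. For $\Im z>0$ the resolvent $R_0(z)=(H_0-z)^{-1}$ is the convolution with
\begin{gather*}
\mathcal G_z(x)=\frac i4H_0^{(1)}(\sqrt z|x|)=-\frac1{2\pi}\log|x|+g(z)+o(1)\quad(x\to0),\\
g(z)=-\frac1{2\pi}\log\frac{\sqrt z}2-\frac\gamma{2\pi}+\frac i4,
\end{gather*}
where $\gamma$ is Euler's constant. For $E>0$, $\mathcal G_E$ and $g(E)$ denote the boundary values. We recall three facts.
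\begin{enumerate}
\item If $Y$ is finite, then $H_{\alpha,Y}$ is selfadjoint \cite{AGHH}, with resolvent
\begin{equation}\tag{1.1}
R_Y(z)=R_0(z)+R_0(z)\delta_Y^*\,\Gamma_Y(z)^{-1}\,\delta_YR_0(z).
\end{equation}
Here $\delta_Yf=(f(y))_{y\in Y}$ and $\delta_Y^*q=\sum_yq_y\delta_y$. The matrix $\Gamma_Y(z)$ has diagonal entries $\alpha-g(z)$ and off-diagonal entries $-\mathcal G_z(y-y')$.
\item For finite $Y$, Cornean, Michelangeli and Yajima \cite{CMY} classified the threshold singularities of $\Gamma_Y^{-1}$. In the regular case they showed that the wave operators are bounded in $L^p$, $1<p<\infty$, so that scattering states disperse like free waves. The singular cases are treated in \cite{Ya}. See \cite{CMiY} for the endpoints in the case of regular potentials.
\item If $Y$ is a sample of a homogeneous Poisson process, or a subset of one, then $H_{\alpha,Y}$ is almost surely selfadjoint \cite{KMN}.
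\end{enumerate}

The constants in (2) depend on $Y$, and the estimates say nothing when the number of centres grows together with the time. That is the regime of multiple scattering, for which Foldy \cite{Fo} used point scatterers and predicted a transport equation for the intensity. In this paper we derive the transport equation from $H_{\alpha,Y}$.

Let $0<\rho\le1$, and let $\Omega$ be any Borel set containing the disc $|x|\le\rho^{-2}$. Let $Y$ be a Poisson process of intensity $\rho$ in $\Omega$. Both $\Omega=\R^2$ and a finite cloud of centres are allowed. We write $\psi_t=e^{-itH_{\alpha,Y}}\psi$.

The scattering amplitude of one centre and the corresponding collision rate are
\begin{equation}\tag{1.2}
\tau_0(E)=\frac1{\alpha-g(E)},\qquad \nu(k)=\frac12|\tau_0(k^2)|^2=2\Im\tau_0(k^2).
\end{equation}
For a function $a(X,\xi)$ on phase space, let $a^\circ(X,\xi)$ be its average over the circle $|\xi'|=|\xi|$. Set
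\begin{gather*}
\mathcal La=2\xi\cdot\nabla_Xa+\nu(|\xi|)(a^\circ-a),\\
\Op(a)f(x)=\frac1{(2\pi)^2}\iint e^{i\xi(x-x')}a\Big(\rho\frac{x+x'}2,\xi\Big)f(x')\,dx'd\xi .
\end{gather*}
The operator $\mathcal L$ generates a flight with velocity $2\xi$ whose direction is resampled uniformly at rate $\nu(|\xi|)$. Scalar products are anti-linear in the first entry, and the Fourier transform is unitary.

\begin{theorem}
There are absolute constants $\kappa>0$ and $n\in\mathbb N$ with the following property. For every $\alpha\in\R$ and every annulus $\mathcal A=\{k_1\le|\xi|\le k_2\}$, $k_1>0$, there is a constant $C$ such that
\begin{multline}\tag{1.3}
\Big(\E\big|\la\psi_t,\Op(a)\psi_t\ra-\la\psi,\Op(e^{\rho t\mathcal L}a)\psi\ra\big|^2\Big)^{1/2}\\
\le C\Big(\rho^\kappa+\|\mathbf 1_{|x|>\rho^{-1-\kappa}}\psi\|_2\Big)\|a\|_{C^n}
\end{multline}
for all $0<\rho\le1$, all $0\le t\le\rho^{-1-\kappa}$, all deterministic $\psi$ with $\|\psi\|_2\le1$ and $\operatorname{supp}\hat\psi\subset\mathcal A$, and all $a\in C^n$ supported in $\{|X|\le\rho^{-\kappa}\}\times\mathcal A$.
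\end{theorem}

For times of order $\rho^{-1}$ this gives the Boltzmann--Grad limit.

\begin{corollary}
Let $\psi^\rho$ be unit vectors such that $\la\psi^\rho,\Op(a)\psi^\rho\ra\to\int a\,df_0$ as $\rho\to0$ for all $a\in C_0^\infty(\R^4)$. Assume that $f_0$ is a probability measure which does not charge $\{\xi=0\}$. Let $f_T$ solve
\[
\partial_Tf+2\xi\cdot\nabla_Xf=\nu(|\xi|)(f^\circ-f)
\]
with initial value $f_0$. Then, for every $T\ge0$ and $a\in C_0^\infty(\R^2\times(\R^2\setminus\{0\}))$,
\[
\la\psi^\rho_{T/\rho},\Op(a)\psi^\rho_{T/\rho}\ra\to\int a\,df_T\quad\text{in }L^2(\P).
\]
\end{corollary}

For longer times the wave spreads over a distance $(t/\rho)^{1/2}$, whereas a free wave spreads over a distance $t$.

\begin{corollary}
Let $\psi\in L^2(\R^2)$ be a fixed unit vector. Let $t=t(\rho)\le\rho^{-1-\kappa}$ satisfy $\rho t\to\infty$ as $\rho\to0$. Then, for every bounded continuous $f$,
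\[
\int f\Big(\frac x{\sqrt{t/\rho}}\Big)|\psi_t(x)|^2dx\to\iint f(x)\,\frac{e^{-|x|^2/4D(\xi)}}{4\pi D(\xi)}\,|\hat\psi(\xi)|^2\,dx\,d\xi
\]
in probability, where
\[
D(\xi)=\frac{2|\xi|^2}{\nu(|\xi|)}=4|\xi|^2\Big[\Big(\alpha+\frac{\gamma+\log(|\xi|/2)}{2\pi}\Big)^2+\frac1{16}\Big].
\]
\end{corollary}

\noindent{\bf Remarks.}

\noindent(1) Nothing is assumed about the strength. For each $\alpha$ there is an energy at which $|\tau_0|=4$, the largest value allowed by unitarity, and this energy is covered.

\noindent(2) The statements concern typical configurations, not only averages, and they involve no averaging in time.

\noindent(3) The exponent $\kappa$ is small and we do not optimize it. The time scales reached are far shorter than those on which Anderson localization is expected in the plane.

\medskip
Most earlier derivations of kinetic equations from a random Schr\"odinger operator concern weak coupling. The linear Boltzmann equation was obtained in that regime by Spohn \cite{Sp} for short kinetic times and by Erd\H os and Yau \cite{EY} for all kinetic times. Convergence in higher mean is due to Chen \cite{Ch}. Diffusion was proved by Erd\H os, Salmhofer and Yau \cite{ESY}, and later by Hern\'andez \cite{He} and by Black, Drogin and Hern\'andez \cite{BDH}. The last two works include dimension two.

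In the low density regime the closest result is that of Eng and Erd\H os \cite{EE}. It treats dimensions $d\ge3$, a small smooth single site potential, averaged observables and times of order $\rho^{-1}$. To our knowledge the low density limit has not been established before in two dimensions or for point interactions, and diffusion has not been derived in any low density quantum model.

We owe the general plan of Sections 2 and 3 to \cite{BDH}. There, $L^p$--$L^q$ resolvent bounds are proved above the kinetic scale, carried slightly below it, and combined with concentration and a self-consistent equation. Point interactions require several new steps, because a single centre is not a small perturbation. The small object for us is the part of $\Gamma_Y$ that couples distant centres. We estimate it by the methods used for random submatrices \cite{BT,Tr}, and we invert the blocks of close pairs exactly. We then obtain the kinetic equation in the time variable, with an error that is small in $L^1(dt)$. This is what gives a statement at fixed times.

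The paper is organized as follows.
\begin{itemize}
\item Section 2 bounds $\Gamma_Y(z)^{-1}$ and the resolvent on a large torus.
\item Section 3 shows that an additional centre scatters almost as if it were alone.
\item Section 4 proves Theorem 1.1, and Section 5 proves the corollaries.
\end{itemize}

\section{The low density behaviour of $\Gamma_Y(z)^{-1}$}

We may assume that $\rho$ is small. Set
\[
K=\rho^{-\kappa},\qquad L=K^4/\rho,\qquad\eta=\rho/K,\qquad\lambda=\log^2(1/\rho).
\]
Constants implicit in $\lesssim$ depend only on $\alpha$, $\mathcal A$ and $\kappa$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\lesssim K^CB$ with an \emph{absolute} exponent $C$. Only finitely many such exponents occur, and $\kappa$ is chosen so small that $K^C\rho^{1/8}\le\rho^\kappa$ for each of them. The symbol $O(\rho^\infty)$ means $O(\rho^m)$ for every $m$.

Fix $\chi\in C_0^\infty((0,\infty))$ with $0\le\chi\le1$ and $\chi=1$ near $[k_1^2,k_2^2]$. Fix also a compact interval $J\subset(0,\infty)$ containing its support.

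Until Subsection 4.4 we work on the torus $\T=\R^2/L\mathbb Z^2$. We identify it with $\Lambda=[-L/2,L/2)^2$, and $|x|$ is the distance on $\T$. Now $Y$ is a Poisson process of intensity $\rho$ on $\T$, and $H_Y$ is the operator with point interactions at $Y$. Formula (1.1) holds with $\mathcal G_z$ replaced by its periodization $G_z$, and with $g$ replaced by the regular part $g_\T$ of $G_z$ at the origin.

We use two standard properties of a Poisson process \cite{LP}. These are the Mecke formula and the Poincar\'e inequality:
\begin{gather}
\E\sum_{y\in Y}F(y,Y)=\rho\int\E F(y,Y\cup y)\,dy,\tag{2.1}\\
\Var F\le\rho\int\E|D_yF|^2dy,\qquad D_yF=F(Y\cup y)-F(Y).\tag{2.2}
\end{gather}

\subsection{The free resolvent}
Let $E$ and $\Re z$ lie in a compact subset of $(0,\infty)$, and let $\eta\le\Im z\le1$. Since $\eta L=K^3$, the asymptotics of the Hankel function give, for $x\in\Lambda$,
\begin{gather}
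|G_z(x)|\lesssim(1+\log_+|x|^{-1})(1+|x|)^{-1/2}e^{-c|x|\Im z},\tag{2.3}\\
|G_z(x)-\mathcal G_E(x)|+|g_\T(z)-g(E)|\lesssim|z-E|(1+|x|)+O(\rho^\infty).\tag{2.4}
\end{gather}
For $z=E+i\eta$ with $E\in J$, let $N_z$ and $S_z$ be the Fourier multipliers with symbols
\[
|\xi^2-z|^{-1/2}\la\xi\ra^{1/5}\qquad\text{and}\qquad|\xi^2-z|^{-1/2}\la\xi\ra^{-1/5}.
\]
Then $R_0(z)=N_zU_zS_z$ with a unitary multiplier $U_z$. Put $\sigma_2=\frac12$, $\sigma_4=\frac18$ and $\sigma_6=\sigma_8=0$.

\begin{lemma}
For $q\in\{2,4,6,8\}$,
\[
\|S_z\delta_y\|_2\lesssim\lambda,\qquad\|N_z\|_{L^2\to L^q}\prec\rho^{-\sigma_q},\qquad\int_J\|N_{E+i\eta}f\|_2^2\,dE\prec\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
The last bound and the case $q=2$ follow directly from the symbol. Next,
\[
|\xi^2-z|^{-1}\la\xi\ra^{\pm2/5}\lesssim\la\xi\ra^{-2\pm2/5}+\sum_{1\le2^j\le1/\eta}\Im(\xi^2-E-i2^j\eta)^{-1}.
\]
The kernel of each term of the sum equals $\Im g_\T=O(1)$ at the origin. This gives the first bound.

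On $\R^2$, each term of the sum is bounded from $L^{q'}$ to $L^q$ for $q=6,8$, uniformly in $j$. This follows from the Stein--Tomas theorem \cite{St}, which bounds the restriction of the Fourier transform to the circle from $L^{q'}$ to $L^2$ for $q\ge6$. To pass to $\T$, split a periodic function into its restrictions to the translates of $\Lambda$. Use the planar bound for the nine nearest translates and the exponential decay of the kernel for the others. The kernel of $\la\xi\ra^{-8/5}$ lies in $L^{q/2}$, so Young's inequality handles the remaining term. Hence $\|N_z\|_{L^2\to L^q}^2\lesssim\log(1/\eta)$ for $q=6,8$. The case $q=4$ follows by interpolation.
\end{proof}

\subsection{Admissible configurations}
The next lemma is a Poisson form of an inequality of Rudelson \cite{Ru}. We prove it by the method of Ahlswede and Winter \cite{AW}.

\begin{lemma}
Let $b_y$, $y\in\T$, be vectors in a Hilbert space with $\|b_y\|^2\le B$ and $\|\rho\int b_yb_y^*\,dy\|\le B$. Then $\|\sum_{y\in Y}b_yb_y^*\|\le\lambda B$ with probability $1-O(\rho^\infty)$. The same holds for a process of smaller intensity.
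\end{lemma}

\begin{proof}
Let $B=1$. Let $M_s$ be the sum over a process of intensity $s\rho$, and put $h(s)=\E\tr(e^{M_s}-1)$. The Golden--Thompson inequality gives $\tr(e^{M+bb^*}-e^M)\le2\la b,e^Mb\ra$ for $\|b\|\le1$. Therefore
\[
h'(s)=\rho\int\E\tr\big(e^{M_s+b_yb_y^*}-e^{M_s}\big)dy\le2\big(\rho L^2+h(s)\big).
\]
Thus $h(s)\le7\rho L^2$ for $s\le1$, and Markov's inequality finishes the proof.
\end{proof}

Let $Z$ be the set of points $z'=E'+iK\rho$ with $E'\in J\cap K\rho\mathbb Z$. For $z'\in Z$ put
\[
A_{z'}(x)=G_{z'}(x)\mathbf 1_{|x|>K},\qquad\mathbf A_Y(z')=\big(A_{z'}(y-y')\big)_{y,y'\in Y}.
\]
We call $Y$ \emph{admissible} if the following four conditions hold.
\begin{enumerate}
\item[(A1)] Every disc of radius $r\ge1$ contains at most $\lambda(1+\rho r^2)$ centres.
\item[(A2)] $\|\delta_YS_{E+i\eta}\|_{L^2\to\ell^2}\le K$ for all $E\in J$.
\item[(A3)] $\|\mathbf A_Y(z')\|\le K^{-1/4}$ for all $z'\in Z$.
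\item[(A4)] Every centre has at most one other centre within distance $K$, and none within distance $\rho$.
\end{enumerate}
Admissibility is invariant under translations, and \emph{every subset of an admissible configuration is admissible}. Let $I=I(Y)$ be the indicator of admissibility. We write $I_y=I(Y\cup y)$ and $I_{y,y'}=I(Y\cup\{y,y'\})$, so that $I_{y,y'}\le I_y\le I$.

\begin{lemma}
For every $y\in\T$,
\begin{equation}\tag{2.5}
\E(1-I_y)+\rho\int\E(I-I_{y'})\,dy'+\rho\int\E(I_y-I_{y,y'})\,dy'\prec\rho .
\end{equation}
\end{lemma}

\begin{proof}
We first show that (A1)--(A3) fail with probability $O(\rho^\infty)$.

For (A1), use the Chernoff bound and a union bound over dyadic radii and a unit net of positions.

For (A2), apply Lemma 2.2 with $b_y=S_z\delta_y$ and $B=CK$. It suffices to take $E$ in a net of spacing $\eta$, because the symbols of $S_z$ at neighbouring energies are comparable.

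For (A3), fix $z'$ and write $A=A_{z'}$. Then
\[
\|A\|_2^2\lesssim(K\rho)^{-1},\qquad\|A*\cdot\|_{L^2\to L^2}\le\|R_0(z')\|+\|G_{z'}\mathbf 1_{|x|\le K}\|_1\lesssim(K\rho)^{-1}.
\]
Colour each centre red or blue by a fair coin. The two colour classes $Y'$ and $Y''$ are independent Poisson processes. Lemma 2.2, applied to $Y''$ and $b_y=A(\cdot-y)$, shows that the Gram matrix of $(b_y)_{y\in Y''}$ has norm $O(\lambda/(K\rho))$, except with probability $O(\rho^\infty)$.

Fix such a $Y''$ that also satisfies (A1), and put $a_y=(A(y-y''))_{y''\in Y''}$. The Gram bound gives $\|\rho\int a_ya_y^*\,dy\|\lesssim\lambda/K$. Summing (2.3) over dyadic annuli gives
\[
|a_y|^2\lesssim\lambda\sum_{2^j\ge K}(1+\rho4^j)2^{-j}e^{-cK\rho2^j}\lesssim\lambda/K .
\]
Now apply Lemma 2.2 to $Y'$ and the vectors $a_y$. It shows that the red--blue block of $\mathbf A_Y$ has norm $O(\lambda K^{-1/2})$, except with probability $O(\rho^\infty)$. In every case this norm is $O(\#Y)$. Since $\mathbf A_Y$ has zero diagonal, it is four times the average of that block over the colourings. Hence $\E(\|\mathbf A_Y\|-C\lambda K^{-1/2})_+=O(\rho^\infty)$. A union bound over $Z$ gives (A3).

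Condition (A4) fails with probability at most $C\rho L^2(\rho^2K^4+\rho^3)\prec\rho$.

It remains to deduce (2.5). Let $m(Y)$ be the number of $y'\in Y$ such that $Y\setminus y'$ is admissible while $Y$ is not. By (2.1) and translation invariance, the three terms of (2.5) are at most
\[
(\rho L^2)^{-1}\E[\#Y(1-I)],\qquad\E m,\qquad(\rho L^2)^{-1}\E[\#Y\,m].
\]
Configurations violating one of (A1)--(A3) contribute $O(\rho^\infty)$, by the Cauchy--Schwarz inequality. For the others $\#Y\prec\rho L^2$. They contribute only if (A4) fails, and then $m\le3$.
\end{proof}

\subsection{Bounds on the resolvent}

\begin{proposition}
If $Y$ is admissible, then
\[
\sup_{E\in J}\|\Gamma_Y(E+i\eta)^{-1}\|\lesssim K^2,\qquad\|\Gamma_Y(i)^{-1}\|+\|R_0(i)\delta_Y^*\|\lesssim1 .
\]
\end{proposition}

\begin{proof}
Let $z'=E'+iK\rho\in Z$. By (A4), the matrix $\Gamma_Y(z')+\mathbf A_Y(z')$ is block diagonal with blocks of size one or two. The blocks are normal matrices. By (2.4), their eigenvalues are within $O(K^2\rho)$ of
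\[
\alpha-g(E')\qquad\text{or}\qquad\alpha-g(E')\mp\mathcal G_{E'}(y-y').
\]
The first number has imaginary part $-1/4$. The second has modulus at least one if $d=|y-y'|$ is below a small constant $d_0$, because $\mathcal G_{E'}$ is unbounded at the origin. If $d\ge d_0$, its imaginary part is $-\frac14(1\pm J_0(\sqrt{E'}d))\le-c$, where $J_0$ is the Bessel function. Together with (A3), this gives $\|\Gamma_Y(z')^{-1}\|\lesssim1$.

The matrix $-\Im\Gamma_Y(z)$ equals $\Im z$ times the Gram matrix of the functions $G_z(\cdot-y)$, so it is positive. Hence, for $v\ne0$, the function $F(z)=\la v,\Gamma_Y(z)^{-1}v\ra$ maps the upper half plane into itself. The Schwarz--Pick lemma gives $|F'|\le|F|/\Im z$. Integrate this inequality from the nearest point of $Z$, first horizontally and then vertically, to $E+i\eta$. We obtain $|F(E+i\eta)|\lesssim(K\rho/\eta)|v|^2=K^2|v|^2$. The norm of a matrix is at most twice its numerical radius, so the first claim follows.

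At $z=i$ the entries outside the blocks are $O(e^{-cK})$, and the argument for the blocks is the same. For $d\ge d_0$ we now use $\Im g(i)\pm\Im\mathcal G_i(y-y')=\frac12\|\mathcal G_i(\cdot-y)\pm\mathcal G_i(\cdot-y')\|_2^2\ge c$. Finally, $\|R_0(i)\delta_Y^*\|^2=\|\Im\Gamma_Y(i)\|\lesssim1$.
\end{proof}

From now on $z=E+i\eta$ with $E\in J$, and we often omit it. Let $G_Y(x,x')$ be the kernel of $R_Y$, which is symmetric. For $y\notin Y$ define
\begin{gather*}
v(y)=(G_z(y-y'))_{y'\in Y},\qquad g_Y(y)=g_\T(z)+{}^tv(y)\Gamma_Y^{-1}v(y),\\
\ell(y)=1+\log_+\frac1{\operatorname{dist}(y,Y)} .
\end{gather*}
Thus $g_Y(y)$ is the regular part of $G_Y(\cdot,y)$ at $y$. All moments of $\ell(y)$ are bounded, and $\ell(y)\prec1$ whenever $I_y=1$.

\begin{lemma}
If $Y$ is admissible, then $R_Y=N_zB_zN_z$ with $\|B_z\|\prec1$. Moreover, for $q\in\{2,4,6,8\}$,
\begin{gather}
\|R_Yf\|_q\prec\rho^{-\sigma_q}\|N_zf\|_2,\qquad|R_Yf(y)|\prec\ell(y)\|N_zf\|_2,\tag{2.6}\\
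\|G_Y(\cdot,y)\|_q\prec\ell(y)\rho^{-\sigma_q},\qquad|g_Y(y)|\prec\ell(y)^2 .\tag{2.7}
\end{gather}
\end{lemma}

\begin{proof}
By (1.1) we may take $B_z=\la D\ra^{-2/5}U_z+U_zS_z\delta_Y^*\Gamma_Y^{-1}\delta_YS_zU_z$. It satisfies $\|B_z\|\prec1$ by (A2) and Proposition 2.4. Next, (A1) and (2.3) give $|v(y)|\prec\ell(y)$, since $\rho L\prec1$. Hence
\[
G_Y(\cdot,y)=N_zU_zS_z\big(\delta_y+\delta_Y^*\Gamma_Y^{-1}v(y)\big)=N_zh_y,\qquad\|h_y\|_2\prec\ell(y).
\]
All the bounds now follow from Lemma 2.1.
\end{proof}

\section{The effect of one additional centre}

Taking a Schur complement in (1.1), we find, for $y\notin Y$,
\begin{gather}
G_{Y\cup y}(x,x')=G_Y(x,x')+\tau_Y(y)G_Y(x,y)G_Y(y,x'),\tag{3.1}\\
\tau_Y(y):=\frac1{\alpha-g_Y(y)}=\big(\Gamma_{Y\cup y}^{-1}\big)_{yy}.\notag
\end{gather}
In particular $\Im\tau_Y(y)>0$, and $|\tau_Y(y)|\prec1$ whenever $I_y=1$. Reading off the logarithmic singularities in (3.1) gives
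\begin{equation}\tag{3.2}
(H_0-z)R_Yf=f+\sum_{y\in Y}q_y\delta_y,\qquad q_y=\tau_{Y\setminus y}(y)\,(R_{Y\setminus y}f)(y).
\end{equation}

\begin{proposition}
Let $y\in\T$, and let $f$ be a deterministic function with $|f(x)|\le(1+|x-y|)^{-4}$. Then
\[
\E|I_y\tau_Y(y)-\tau_0(E)|^4+\E\Big|I_y(R_Yf)(y)-\int_\Lambda\mathcal G_E(x)f(y+x)\,dx\Big|^4\prec\rho .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: fluctuations.} Let $h$ be one of the three quantities $\tau_Y(y)$, $g_Y(y)$ and $R_Yf(y)$, and let $F=I_yh$. By duality, Lemma 2.1 gives $\|N_zf\|_2\prec\|f\|_{6/5}\lesssim1$. Hence $|F|\prec1$.

If $I_{y,y'}=1$, then (3.1) yields
\[
|D_{y'}h|\prec d(y'):=|G_Y(y,y')|\big(|G_Y(y,y')|+|R_Yf(y')|\big).
\]
For $h=\tau_Y(y)$ we have used here that $D_{y'}\tau_Y(y)=\tau_{Y\cup y'}(y)\tau_Y(y)D_{y'}g_Y(y)$. It follows that
\[
|D_{y'}F|\prec I_y\,d(y')+(I_y-I_{y,y'}).
\]
By (2.6) and (2.7) with $q=4$ and $q=8$, we have the deterministic bounds
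\[
I_y\,\rho\int d^2\prec\rho^{1/2},\qquad I_y\,\rho\int d^4\prec\rho .
\]
Thus (2.2) and (2.5) give $\Var F\prec\rho^{1/2}$.

Let $F_0=F-\E F$ and apply (2.2) to $|F_0|^2$. Using (2.5) and $|F_0|\prec1$ for the terms containing $I_y-I_{y,y'}$, we get
\begin{align}
\E|F_0|^4&\le(\Var F)^2+8\,\E\Big[|F_0|^2\rho\int|D_{y'}F|^2dy'\Big]+2\rho\int\E|D_{y'}F|^4dy'\notag\\
&\prec\rho+\rho^{1/2}\Var F\prec\rho .\tag{3.3}
\end{align}

\emph{Step 2: means.} By translation invariance, $\tau_*=\E[I_{y'}\tau_Y(y')]$ does not depend on $y'$. It satisfies $\Im\tau_*\ge0$ and $|\tau_*|\prec1$. Put $\tilde z=z+\rho\tau_*$. Then $\Im\tilde z\ge\eta$ and $|\tilde z-E|\prec\rho$.

Let $u=R_Yf$, where $f$ is either as in the statement or equal to $\delta_y$. In both cases $\E I\|u\|_2^2\prec\rho^{-1}$. Multiply (3.2) by $I$ and apply (2.1). This gives
\[
(H_0-\tilde z)\E[Iu]=(\E I)f+\rho r,\qquad r(y')=\E\big[(I_{y'}\tau_Y(y')-\tau_*)\,Iu(y')\big].
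\]
By the Cauchy--Schwarz inequality and Step 1, $\|r\|_2^2\prec\rho^{1/2}\rho^{-1}$. Also $\|G_{\tilde z}\|_2^2\lesssim\eta^{-1}$. Therefore
\[
\big\|\E[Iu]-(\E I)R_0(\tilde z)f\big\|_\infty\le\rho\|G_{\tilde z}\|_2\|r\|_2\prec\rho^{1/4}.
\]
We evaluate this at $y$. When $f=\delta_y$ the logarithms cancel. The limit $x\to y$ then commutes with the expectation, because $I|G_Y(x,y)-G_z(x-y)|\prec\ell(x)\ell(y)$ is uniformly integrable. Replacing $I$ by $I_y$ costs $O_\prec(\rho^{1/2})$, by (2.5)--(2.7). With (2.4) we conclude that
\begin{gather*}
\E[I_yg_Y(y)]=g(E)+O_\prec(\rho^{1/4}),\\
\E[I_yR_Yf(y)]=\int_\Lambda\mathcal G_E(x)f(y+x)\,dx+O_\prec(\rho^{1/4}).
\end{gather*}
Together with (3.3), this proves the second assertion, and also $\E|I_yg_Y(y)-g(E)|^4\prec\rho$. The first assertion follows from (2.5) and the identity $\tau_Y-\tau_0=\tau_Y\tau_0(g_Y-g(E))$.
\end{proof}

\section{Proof of Theorem 1.1}

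We may assume that $a$ is real and $\|a\|_{C^n}\le1$. Symbols that are $\rho L$-periodic in $X$ define operators on $\T$.

All our symbols have $\xi$-support in a fixed compact set. The kernel of $\Op(a)$ is therefore bounded by $C\|a\|_{C^m}(1+|x-x'|)^{-m}$. Schur's test and Taylor's formula then give three facts, with constants controlled by a fixed number of derivatives. The operator $\Op(a)$ is bounded. We have $\Op(a)\Op(b)=\Op(ab)+O(\rho)$. The left quantization $a(\rho x,D)$ equals $\Op(a)+O(\rho)$. Moreover,
\begin{equation}\tag{4.1}
i[H_0,\Op(a)]=\rho\Op(2\xi\cdot\nabla_Xa).
\end{equation}
We take $n$ large enough for these bounds and for those below.

The semigroup $e^{T\mathcal L}$ is a contraction in the supremum norm. It preserves the condition $\xi\in\mathcal A$ on the support, and it enlarges the $X$-support at speed at most $2k_2$. Differentiating the equation in $X$, in $|\xi|$ and in the angle gives $\|e^{T\mathcal L}a\|_{C^n}\lesssim(1+T)^n$. This is $\prec1$ for $T\le K$.

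We first prove the theorem on the torus.

\begin{proposition}
Let $\psi\in L^2(\T)$ be deterministic, with $\|\psi\|_2\le2$ and $\chi(H_0)\psi=\psi$. Put $\psi_t=e^{-itH_Y}\psi$. Let $a$ be a real periodic symbol with $\xi$-support in $\mathcal A$ and $\|a\|_{C^n}\le1$. Then, for $0\le t\le K/\rho$,
\[
\E\,I\big|\la\psi_t,\Op(a)\psi_t\ra-\la\psi,\Op(e^{\rho t\mathcal L}a)\psi\ra\big|^2\prec\rho^{1/4}.
\]
\end{proposition}

\subsection{Short times}

\begin{lemma}
For $s\in\R$,
\[
\E I\|\psi_s-e^{-isH_0}\psi\|_2^2\lesssim(1+|s|)^2\rho,\qquad\E I\|\chi(H_Y)\psi-\psi\|_2^2\lesssim\rho .
\]
\end{lemma}

\begin{proof}
Let $r=R_Y(i)$ and $r_0=R_0(i)$. For deterministic $h$, (1.1) and Proposition 2.4 give
\[
\E I\|(r-r_0)h\|_2^2\lesssim\E|\delta_Yr_0h|^2=\rho\|r_0h\|_2^2 .
\]
Write $\psi=r_0^2f$ with $\|f\|_2\lesssim1$. The first bound follows by integrating
\[
\frac d{ds}\,e^{isH_Y}rr_0e^{-isH_0}f=ie^{isH_Y}(r_0-r)e^{-isH_0}f
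\]
and replacing $r$ by $r_0$ at both endpoints. The second bound follows from the first by Fourier inversion of $\chi$.
\end{proof}

Together with (4.1), this proves Proposition 4.1 for $t\le K$.

For larger times we remove the energies outside $J$. For a function $c$ of $E$, set
\[
\Phi[c](t)=\frac1{2\pi i}\int\chi(E)e^{-itE}c(E)\,dE .
\]
By Plancherel's theorem, $\|\Phi[c]\|_{L^2(\R)}\le\|c\|_{L^2(J)}$. Define
\[
u(E)=R_Y(E+i\eta)\psi,\qquad\varphi=\Phi[u],\qquad w(E)=\|N_{E+i\eta}\psi\|_2 .
\]
The weight $w$ is deterministic, and $\int_Jw^2\prec1$ by Lemma 2.1.

Let $k(t)=(2\pi)^{-1}\int\chi(E)e^{-itE}dE$, which is a Schwartz function. Then
\[
\varphi(t)=\int_0^\infty k(t-s)e^{-\eta s}\psi_s\,ds .
\]
Hence $\|\varphi(t)\|_2\lesssim1$ and $\int\|\varphi(t)\|_2^2dt\lesssim\eta^{-1}$. For $t\ge K$ we also have $\varphi(t)=e^{-\eta t}\chi(H_Y)\psi_t+O(\rho)$. By Lemma 4.2,
\begin{equation}\tag{4.2}
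\E I\|e^{\eta t}\varphi(t)-\psi_t\|_2^2\lesssim\rho,\qquad K\le t\le K/\rho .
\end{equation}

\subsection{The kinetic equation for the mean}
Put $W_t(a)=\E I\la\varphi(t),\Op(a)\varphi(t)\ra$, and define $e_t(a)$ by
\[
(\partial_t+2\eta)W_t(a)=\rho W_t(\mathcal La)+e_t(a).
\]

\begin{lemma}
For real, time independent symbols $a$ with $\xi$-support in $\mathcal A$,
\[
\int_K^\infty|e_t(a)|\,dt\prec\rho^{1/8}\|a\|_{C^{n-1}} .
\]
\end{lemma}

\begin{proof}
Let $\|a\|_{C^{n-1}}=1$ and $A=\Op(a)$. Applying $\Phi$ to (3.2) gives
\[
\partial_t\varphi=-iH_0\varphi-\eta\varphi+k(t)\psi+i\sum_{y\in Y}\Phi[q_y]\,\delta_y .
\]
The operator $A$ is selfadjoint and smoothing. By (4.1),
\begin{gather*}
(\partial_t+2\eta)W_t(a)=\rho W_t(2\xi\cdot\nabla_Xa)+\mathcal C(t)+O(|k(t)|),\\
\mathcal C(t)=2\Im\E I\sum_{y\in Y}\overline{\Phi[q_y](t)}\,(A\varphi(t))(y).
\end{gather*}
We have $\int_K^\infty|k|=O(\rho^\infty)$, so only $\mathcal C$ has to be analysed.

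Let $f_y$ be the kernel $A(y,\cdot)$. By (2.1), (3.1) and (3.2),
\begin{gather}
\mathcal C(t)=2\rho\Im\E I\int_\T\overline{P_1(t,y)}\,\big((A\varphi(t))(y)+P_2(t,y)\big)\,dy,\tag{4.3}\\
P_j(\cdot,y)=\Phi[m_j(\cdot,y)u(\cdot,y)],\notag\\
m_1(E,y)=I_y\tau_Y(y),\qquad m_2(E,y)=I_y\tau_Y(y)(R_Yf_y)(y).\notag
\end{gather}
Define
\[
b(E,X)=\frac1{(2\pi)^2}\int\frac{a(X,\xi)}{\xi^2-E-i0}\,d\xi .
\]
This function has at most two derivatives fewer than $a$, and
\begin{equation}\tag{4.4}
\Im b(\xi^2,X)=\tfrac14a^\circ(X,\xi).
\end{equation}
Choose a real $\chi_1\in C_0^\infty((0,\infty))$ equal to one on $J$, and put $\beta_1=\chi_1\tau_0$ and $\beta_2=\chi_1\tau_0b$. We have $|f_y(x)|\lesssim(1+|x-y|)^{-4}$ and $\int_\Lambda\mathcal G_E(x)f_y(y+x)\,dx=b(E,\rho y)+O(\rho)$. So Proposition 3.1 gives
\begin{equation}\tag{4.5}
\E|m_j(E,y)-\beta_j(E,\rho y)|^4\prec\rho,\qquad E\in J,\quad j=1,2 .
\end{equation}

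We measure functions of $(t,y)$ in the norm $\|F\|_*^2=\E I\iint|F|^2\,dy\,dt$, so that $\|\varphi\|_*\prec\rho^{-1/2}$. We claim that
\begin{equation}\tag{4.6}
\|P_j-\Op(\beta_j(\xi^2,X))\varphi\|_*\prec\rho^{-3/8}.
\end{equation}
By Plancherel's theorem, H\"older's inequality, (2.6) and (4.5),
\begin{align*}
\|\Phi[(m_j-\beta_j)u]\|_*^2&\le\int_J\E I\,\|m_j-\beta_j\|_{L^4(\T)}^2\|u(E)\|_4^2\,dE\\
&\prec(L^2\rho)^{1/2}\rho^{-1/4}\int_Jw^2\prec\rho^{-3/4}.
\end{align*}
Next write $\beta_j(E,X)=\int\tilde\beta_j(s,X)e^{isE}ds$, and let $\beta_j^{\rm left}=\int\tilde\beta_j(s,\rho y)e^{isH_0}ds$. The multiplier $\min(1,|H_0-E|)N_z$ is uniformly bounded. Hence, for admissible $Y$, Lemma 2.5 gives
\[
\|(\beta_j^{\rm left}-\beta_j(E,\rho y))u(E)\|_2\lesssim\|\min(1,|H_0-E|)u(E)\|_2\prec w(E).
\]
Thus $\|\Phi[\beta_ju]-\beta_j^{\rm left}\varphi\|_*\prec1$. Finally, $\beta_j^{\rm left}=\Op(\beta_j(\xi^2,X))+O(\rho)$. This proves (4.6).

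Insert (4.6) into (4.3) and use the product rule for $\Op$. Up to an error whose $L^1(dt)$ norm is $O_\prec(\rho\cdot\rho^{-3/8}\rho^{-1/2})=O_\prec(\rho^{1/8})$, we obtain
\[
\mathcal C(t)=\rho W_t\big(2\Im\big[\overline{\beta_1}(a+\beta_2)\big]\big).
\]
By (1.2) and (4.4), the symbol in this formula is
\[
-2(\Im\tau_0)\,a+\tfrac12|\tau_0|^2a^\circ=\nu(|\xi|)(a^\circ-a).\qedhere
\]
\end{proof}

Fix $K\le t\le K/\rho$ and let $a_s=e^{\rho(t-s)\mathcal L}a$. Then
\[
\frac d{ds}\big(e^{2\eta s}W_s(a_s)\big)=e^{2\eta s}e_s(a_s),\qquad e^{2\eta s}\le e^2\quad(K\le s\le t).
\]
The functional $e_s$ is linear, and $a_s=a+\rho\int_s^t\mathcal La_{s'}\,ds'$. Therefore Lemma 4.3 gives
\[
\int_K^t|e_s(a_s)|\,ds\le\int_K^t|e_s(a)|\,ds+\rho\int_K^t\int_K^t|e_s(\mathcal La_{s'})|\,ds\,ds'\prec\rho^{1/8}.
\]
At $s=K$ we use (4.2), Lemma 4.2, (4.1) and $\E(1-I)\prec\rho$. The result is
\begin{equation}\tag{4.7}
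e^{2\eta t}W_t(a)=\la\psi,\Op(e^{\rho t\mathcal L}a)\psi\ra+O_\prec(\rho^{1/8}).
\end{equation}

\subsection{The variance}

\begin{lemma}
For every $t$, the variable $F=I\la\varphi(t),\Op(a)\varphi(t)\ra$ satisfies $\Var F\prec\rho^{1/2}$.
\end{lemma}

\begin{proof}
Let $Y$ be admissible, and put $V_f(y)^2=\int_J|R_Y(E+i\eta)f(y)|^2dE$. By Minkowski's inequality, (2.6) and Lemma 2.1,
\[
\|V_f\|_4\prec\rho^{-1/8}\|f\|_2,\qquad I_yV_f(y)\prec\|f\|_2 .
\]
These bounds hold for all $f$, including those that depend on $Y$.

Suppose that $I_y=1$. By (3.1), adding the centre $y$ changes $\varphi(t)$ by
\[
\zeta_y=\Phi\big[\tau_Y(y)\,u(\cdot,y)\,G_Y(\cdot,y)\big](t).
\]
For $h\in L^2$ we have $|\la h,\zeta_y\ra|\prec V_\psi(y)V_{\bar h}(y)$. In particular $\|\zeta_y\|_2\prec V_\psi(y)$. Taking $h=\Op(a)\varphi(t)$, we get, for every $y$,
\[
|D_yF|\prec I\,V_\psi(y)\big(V_{\bar h}(y)+V_\psi(y)\big)+(I-I_y).
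\]
Now (2.2) and (2.5) give $\Var F\prec\rho\cdot\rho^{-1/2}+\rho$.
\end{proof}

Proposition 4.1 follows from (4.2), (4.7) and Lemma 4.4.

\subsection{From the torus to the plane}
Let $Y$, $\psi$ and $a$ be as in Theorem 1.1. Write $H=H_{\alpha,Y}$, and let $H^\T$ be the operator on $\T$ with centres $Y\cap\Lambda$. The event that $Y\cap\Lambda$ is not admissible contributes $O_\prec(\rho^{1/2})$ to (1.3). So we work on its complement, and we measure errors in $L^2(\P)$.

Take a Schwartz function $\vartheta$ with $\vartheta(0)=1$, $|\vartheta|\le1$ and $\hat\vartheta\in C_0^\infty$. Put $\psi'=\vartheta(\rho x/K^2)\psi$. Then
\[
\|\psi-\psi'\|_2\lesssim\varepsilon:=K^{-1}+\|\mathbf 1_{|x|>K/\rho}\psi\|_2 .
\]
Outside $|x|\le L/16$ the function $\psi'$ is $O(\rho^\infty)$ in $L^2$, with rapid decay over the translates of $\Lambda$. Its periodization $\psi^\T$ therefore agrees with it on $\Lambda$ up to $O(\rho^\infty)$. Moreover, $\chi(H_0)\psi^\T=\psi^\T$.

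Choose a smooth function $\theta$ with the following properties: $\theta=1$ for $|x|\le L/8$; $\theta=0$ for $|x|\ge L/3$; $\theta$ is constant on the unit disc around each centre; and $|\nabla\theta|+|\Delta\theta|\lesssim1/L$. To construct it, start from a cutoff at scale $L$ and flatten it near each centre, treating two centres at distance at most $10$ together. This is possible by (A4).

If $\phi\in D(H^\T)$, then $\theta\phi\in D(H)$. The interior elliptic estimate, used away from the centres, gives
\[
\|H\theta\phi-\theta H^\T\phi\|_2=\|2\nabla\theta\cdot\nabla\phi+(\Delta\theta)\phi\|_2\lesssim L^{-1}\big(\|H^\T\phi\|_2+\|\phi\|_2\big).
\]
Apply Duhamel's formula with $\phi=\chi(H^\T)\psi^\T$, and use Lemma 4.2. Since $t/L\le K^{-3}$, we obtain
\[
\E I\,\big\|e^{-itH}\psi-\theta e^{-itH^\T}\psi^\T\big\|_2^2\lesssim\varepsilon^2 .
\]

The symbols $a$ and $e^{\rho t\mathcal L}a$ are supported in $|X|\lesssim K$, that is, in $|x|\lesssim K/\rho\ll L$. By the decay of the kernels, their expectations in $\theta e^{-itH^\T}\psi^\T$ and in $\psi'$, respectively, agree with those of the periodized symbols on $\T$ up to $O_\prec(\rho)$. Periodization commutes with $e^{T\mathcal L}$, so Proposition 4.1 applies.

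It remains to replace $\psi'$ by $\psi$ in $\la\psi',\Op(e^{\rho t\mathcal L}a)\psi'\ra$. The semiclassical Calder\'on--Vaillancourt theorem \cite[Theorem 4.23]{Zw} gives
\[
\|\Op(b)\|\lesssim\sup|b|+\rho^{1/2}\|b\|_{C^n}.
\]
Hence $\|\Op(e^{\rho t\mathcal L}a)\|\lesssim1$, and the replacement costs $O(\varepsilon)$. The total error is $O(\varepsilon)+O_\prec(\rho^{1/8})$. By the choice of $\kappa$, this proves (1.3). \qed

\section{Proof of Corollaries 1.2 and 1.3}

\subsection{Proof of Corollary 1.2}
Since $f_0$ is a probability measure, no mass of $\psi^\rho$ escapes to infinity in $(\rho x,\xi)$. Thus $\|\mathbf 1_{|x|>K/\rho}\psi^\rho\|_2\to0$.

Let $\varepsilon>0$. Since $f_0$ does not charge $\{\xi=0\}$, there is $\zeta\in C_0^\infty(\R^2\setminus\{0\})$ with $0\le\zeta\le1$ and $\limsup_{\rho\to0}\|\psi^\rho-\zeta(D)\psi^\rho\|_2\le\varepsilon$. Apply Theorem 1.1 to $\zeta(D)\psi^\rho$, with an annulus containing the supports of $\zeta$ and of $a$. Returning to $\psi^\rho$ changes both expectations in (1.3) by $O(\varepsilon)$, with a constant depending only on $a$ and $T$. Finally,
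\[
\la\psi^\rho,\Op(e^{T\mathcal L}a)\psi^\rho\ra\to\int e^{T\mathcal L}a\,df_0=\int a\,df_T .
\]
Letting $\varepsilon\to0$ completes the proof. \qed

\subsection{Proof of Corollary 1.3}
By unitarity we may assume that $\hat\psi\in C_0^\infty(\R^2\setminus\{0\})$. The limit is a probability measure, so it suffices to treat $f\in C_0^\infty$.

Let $T=\rho t$. Let $\zeta\in C_0^\infty(\R^2\setminus\{0\})$ be radial, with $0\le\zeta\le1$ and $\zeta=1$ on $\operatorname{supp}\hat\psi$. The symbol $a=f(X/\sqrt T)\zeta(\xi)$ is bounded in $C^n$ and has the support required in Theorem 1.1. Since $\|e^{T\mathcal L}a\|_{C^n}\prec1$ and $\psi$ is a Schwartz function,
\[
\la\psi,\Op(e^{T\mathcal L}a)\psi\ra=\int|\hat\psi(\xi)|^2\,(e^{T\mathcal L}a)(0,\xi)\,d\xi+O_\prec(\rho).
\]
On $\operatorname{supp}\hat\psi$, the value $(e^{T\mathcal L}a)(0,\xi)$ is the expectation of $f(X_T/\sqrt T)$, where $X_T$ is the position of the random flight started at $(0,\xi)$. After the first collision its steps are independent and centred, with variance $4|\xi|^2/\nu^2$ in each coordinate, and they occur at rate $\nu$. By the central limit theorem, $X_T/\sqrt T$ converges to a centred Gaussian with variance $4|\xi|^2/\nu=2D(\xi)$ in each coordinate. Theorem 1.1 therefore gives the asserted limit for $\la\psi_t,f(x/\sqrt{t/\rho})\zeta(D)\psi_t\ra$.

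Now let $f$ increase to $1$. This shows that $\|\zeta(D)\psi_t\|_2\to1$ in probability. Hence the mass of $\hat\psi_t$ outside $\operatorname{supp}\zeta$ tends to zero in probability. Repeating the argument with a cutoff equal to one on $\operatorname{supp}\zeta$ removes the factor $\zeta(D)$. \qed

\end{document}
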